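\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fR}{\mathfrak R}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\sn}{\mathsf n}
\newcommand{\DS}{\Delta_\Sigma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title{Stationary fluctuations of lozenge tiling dynamics in general domains}
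\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider uniformly random lozenge tilings of simply connected regions that approximate a domain with piecewise smooth boundary and arbitrary boundary heights. We prove that the stationary height fluctuations of the tower dynamics of Luby, Randall and Sinclair converge, on the liquid region, to a two-dimensional stochastic heat equation with additive noise and Dirichlet boundary conditions. This answers a question of Labb\'e, Laslier, Toninelli and Zambotti, who treated surfaces with two level lines. We prove the same result for the single-flip Glauber dynamics, which is not of gradient type. No central limit theorem is assumed for these regions: the convergence of the height function to the Gaussian free field, predicted by Kenyon and Okounkov, follows in the same generality.
\end{abstract}

\maketitle
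\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the large-scale behaviour, at equilibrium, of Markov chains on lozenge tilings. A tiling is a discrete surface, and under the uniform measure its height is expected to fluctuate like a Gaussian free field. On the diffusive time scale, a reversible local dynamics should then converge to a linear stochastic PDE that preserves this field.

Labb\'e, Laslier, Toninelli and Zambotti \cite{LLTZ} proved a black box theorem for the convergence of stationary Markov processes, and applied it to a surface with two level lines. They asked whether some generalization of it could handle the \emph{tower dynamics} of \cite{LRS,Wi} with a number of level lines proportional to the size $N$ of the system. Their theorem requires the resolvents to be equicontinuous in a metric for which the invariant measures converge. It does not apply directly here, because the tower dynamics contracts the $L^1$ distance whereas the free field is not a function.

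We answer this question for all simply connected domains with piecewise smooth boundary, and all boundary heights. Let $U$ be the liquid region of the limit shape, $\rho_1,\rho_2,\rho_3$ the local densities of the three lozenges, and $\Sigma$ the Hessian of the surface tension at the local slope. Theorem \ref{th:tower} states that the centred height function of the stationary tower dynamics converges to the stationary solution of
\begin{equation}\label{eq:she}
\partial_t u=\kappa\,\dv(\Sigma\nabla u)+\sqrt{2\kappa}\,\dot W\quad\text{in }U,\qquad u=0\quad\text{on }\partial U,
\end{equation}
where $\dot W$ is a space-time white noise and the mobility is $\kappa=\sin(\pi\rho_1)\sin(\pi\rho_3)/(\pi\sin(\pi\rho_2))$. Theorem \ref{th:glauber} gives the same conclusion for the single-flip Glauber dynamics, with a positive mobility defined by a variational formula.

For the tower dynamics, Wilson \cite{Wi} obtained a diffusive bound on the spectral gap, and Laslier and Toninelli \cite{LT1,LT2} identified the mobility and proved a hydrodynamic limit. Equation \eqref{eq:she} is the linearization of their equation, with noise added. For the single-flip dynamics, the earlier results that we know of concern mixing times, see \cite{CMT,AT}.

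At a fixed time, our result is the convergence to the Gaussian free field conjectured by Kenyon and Okounkov \cite{KO} (Corollary \ref{cor:gff}). This was known for certain domains without frozen regions \cite{Ke,BLR,La}, for trapezoids and some of their gluings \cite{Pe,BG,BGG}, and, by recent work of Huang \cite{Hu}, for simply connected polygons with a connected liquid region. We do not use these theorems. Our main external input is the convergence of local statistics proved by Aggarwal \cite{Ag}.

The proof starts from an exact Bochner identity for the tower dynamics. It plays the role that the Helffer--Sj\"ostrand representation \cite{HS} has for $\nabla\phi$ models in \cite{NS,GOS}; Bochner identities for other particle systems appear in \cite{BCDP}. The gradient condition of \cite{Wi,LT1} makes the drift linear for test functions that are constant along the towers. Towers can be taken in three directions, and we identify the drift for all test functions by comparing two of them through a commutator estimate. The boundary condition comes from a maximum principle and a conservation law. For the single-flip dynamics we follow the non-gradient method of Varadhan \cite{Va}, and prove the required decomposition of closed forms by a Perron--Frobenius argument.

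Several questions are left open. We do not treat $k=o(N)$ level lines, and in particular a fixed $k\ge3$, since the liquid region is then empty. We do not consider multiply connected domains or non-stationary initial conditions. Finally, we have no closed formula for the mobility of the single-flip dynamics.

\subsection*{Organization of the paper}
In Section \ref{sec:bb} we give a convergence criterion for distribution-valued limits. Its assumptions are checked for the tower dynamics in Section \ref{sec:tower}, which is the core of the paper, and for the single-flip dynamics in Section \ref{sec:glauber}.

\section{A black box theorem}\label{sec:bb}

The criterion below is a variant of the classical martingale characterization of Ornstein--Uhlenbeck processes, see \cite[Chap.~11]{KL}. It uses only compactly supported test functions, and it asks only for a variance bound on the invariant measures.

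\subsection*{Assumption on the limit}
Let $U\subset\R^2$ be open, let $\Sigma$ be a smooth field of positive definite symmetric matrices on $U$, and let $\kappa>0$ be continuous on $U$. Both may degenerate at $\partial U$. Set
\[
\DS\psi=\dv(\Sigma\nabla\psi),\qquad \cD(\psi)=\int\nabla\psi\cdot\Sigma\nabla\psi,\qquad
\|\theta\|_*=\sup_{\psi\in C_c^\infty(U),\ \cD(\psi)\le1}\int\theta\psi .
\]

\begin{assumption}[Transience]\label{as:trans}
We have $\|\theta\|_*<\infty$ for every $\theta\in C_c(U)$.
\end{assumption}

Let $\mathcal F$ be the domain of the closure of $(\cD,C_c^\infty(U))$ in $\mathsf H=L^2(U,dx/\kappa)$, and let $A$ be the associated self-adjoint extension of $\kappa\DS$. The semigroup $e^{tA}$ preserves positivity, and
\begin{equation}\label{eq:green}
\|\psi/\kappa\|_*^2=\int_0^\infty\langle\psi,e^{rA}\psi\rangle_{\mathsf H}\,dr .
\end{equation}
By the stationary solution of \eqref{eq:she} we mean the centred Gaussian process with covariance
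\[
\E[u_t(\theta)u_s(\theta')]=\int_{|t-s|}^\infty\langle\kappa\theta,e^{rA}(\kappa\theta')\rangle_{\mathsf H}\,dr .
\]

\subsection*{Assumptions on the approximating processes}
For each $N$, consider a stationary reversible Markov chain on a finite set, with generator $\cL_N$, invariant measure $m_N$ and Dirichlet form $\cE_N$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(m_N)$, and set
\[
\Gamma_N(f)=\tfrac12\cL_N(f^2)-f\cL_Nf,\qquad
\|f\|_{-1}=\sup\{\langle f,\Phi\rangle:\ \|\Phi\|^2+\cE_N(\Phi)\le1\}.
\]
Let $u_N$ be a signed measure on $U$ that depends on the state of the chain, and fix $\beta>1$.

\begin{assumption}[Tightness]\label{as:tight}
The processes $u_N$ are tight in $\mathbb D([0,\infty),H^{-\beta}_{\rm loc}(U))$, with continuous limit points.
\end{assumption}

\begin{assumption}[Variance]\label{as:var}
We have $\limsup_N\|u_N(\theta)\|\le\|\theta\|_*$ for every $\theta\in C_c(U)$.
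\end{assumption}

\begin{assumption}[Drift]\label{as:drift}
For $\psi\in C_c^\infty(U)$ and $\varepsilon>0$ there are functions $f_N$, whose largest jump tends to $0$, such that
\[
\|f_N-u_N(\psi/\kappa)\|\to0,\qquad \limsup_N\|\cL_Nf_N-u_N(\DS\psi)\|_{-1}\le\varepsilon,
\]
and $\Gamma_N(f_N)$ converges in $L^1(m_N)$ to a constant within $\varepsilon$ of $\|\psi\|^2_{\mathsf H}$.
\end{assumption}

\begin{theorem}\label{th:bb}
Under Assumptions \ref{as:trans}--\ref{as:drift}, $u_N$ converges in law in $\mathbb D([0,\infty),H^{-\beta}_{\rm loc}(U))$ to the stationary solution of \eqref{eq:she}.
\end{theorem}

\begin{proof}
Let $X$ be a limit point, and let $H_*$ be the completion of $C_c^\infty(U)$ for $\|\cdot\|_*$; it contains $C_c(U)$. By Assumption \ref{as:var}, $X_t$ extends to a contraction from $H_*$ to $L^2$. It is strongly continuous in $t$, because $X$ is stationary and continuous.

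\emph{Step 1: the martingale problem.} For $\psi\in C_c^\infty(U)$ set
\[
M_t(\psi)=X_t(\psi/\kappa)-X_0(\psi/\kappa)-\int_0^tX_r(\DS\psi)\,dr .
\]
By the spectral theorem, the integral over $[0,t]$ of a function $f$ along the chain has $L^2$ norm at most $C_t\|f\|_{-1}$. Hence the discrete analogue of $M_t(\psi)$ differs from the Dynkin martingale of $f_N$ by $O(\varepsilon)+o(1)$ in $L^2$. We apply the martingale central limit theorem and let $\varepsilon\to0$. This shows that $M_t(\psi)-M_s(\psi)$ is a centred Gaussian variable of variance $2(t-s)\|\psi\|_{\mathsf H}^2$, independent of $(X_r)_{r\le s}$.

\emph{Step 2: more test functions.} Let $0\le\psi\in\mathcal F$ with $\|\psi/\kappa\|_*<\infty$, and let $\psi_n\in C_c^\infty(U)$ tend to $\psi$ in $\mathcal F$ and a.e. The functions $\psi_n'=\psi\wedge\psi_n^+$ are bounded, have compact support, and tend to $\psi$ in $\mathcal F$. By \eqref{eq:green}, positivity and dominated convergence, $\|(\psi-\psi'_n)/\kappa\|_*\to0$. Mollifying $\psi'_n$ gives an approximation in both senses by elements of $C_c^\infty(U)$. Since $\|\DS\psi\|_*^2=\cD(\psi)$, Step 1 extends to such $\psi$ and to their linear combinations.

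\emph{Step 3: identification.} By \eqref{eq:green}, the formula $S_t(\psi/\kappa)=(e^{tA}\psi)/\kappa$ defines a contraction semigroup on $H_*$, which tends strongly to $0$ as $t\to\infty$. For $\psi\in C_c^\infty(U)$, Step 2 applies to $\psi_r=e^{(t-r)A}\psi$. The map $r\mapsto\psi_r/\kappa$ is $C^1$ in $H_*$, with derivative $-\DS\psi_r$. Along partitions of $[s,t]$ with vanishing mesh we therefore have, in $L^2$,
\[
\sum_k\big(M_{r_{k+1}}-M_{r_k}\big)(\psi_{r_k})\longrightarrow X_t(\theta)-X_s(S_{t-s}\theta),\qquad\theta=\psi/\kappa .
\]
So the right-hand side is centred Gaussian with variance $\|\theta\|_*^2-\|S_{t-s}\theta\|_*^2$, and independent of $(X_r)_{r\le s}$. This extends to all $\theta\in H_*$ by density. Letting $t\to\infty$ and using stationarity, we see that $X_0(\theta)$ is centred Gaussian with variance $\|\theta\|_*^2$. These two facts identify the finite-dimensional distributions.
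\end{proof}

\section{The tower dynamics}\label{sec:tower}

\subsection{Model and notations}\label{ss:model}

We draw the triangular lattice on $\Z^2$, with edges parallel to $\be_1$, $\be_2$ and $\be_1+\be_2$. A \emph{height function} is an integer-valued function whose increments along these three vectors belong to $\{0,1\}$. Its \emph{particles} are the horizontal and vertical edges with increment $1$ and the diagonal edges with increment $0$. Each triangle has exactly one particle among its sides. The particles thus define a perfect matching of the triangles, that is, a lozenge tiling.

We also view $h$ as a stack of cubes. The \emph{cube} $(x,s)\in\Z^2\times\Z$ is present if $h(x)\ge s$, and it \emph{rests on} the cubes $(x+\be_1,s)$, $(x+\be_2,s)$ and $(x-\be_1-\be_2,s-1)$. A function $h$ is a height function exactly when every present cube rests on present cubes. This relation generates a partial order isomorphic to that of $\Z^3$.

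Let $\fR\subset\R^2$ be a bounded open set whose boundary is a piecewise smooth simple closed curve. Let $R_N\subset N\overline\fR$ be tileable simply connected unions of triangles. We assume, as in \cite{CKP,Ag}, that $R_N/N$ and its boundary converge to $\overline\fR$ and $\partial\fR$, and that the boundary heights divided by $N$ converge to a function on $\partial\fR$. Let $V_N$ be the set of interior vertices of $R_N$, let $\Omega_N$ be the set of height functions of its tilings, and let $m_N$ be the uniform measure on $\Omega_N$. We set $Z=|\Omega_N|$ and
\[
u_N(\theta)=\frac1{N^2}\sum_{x\in V_N}\theta(x/N)\big(h(x)-m_N[h(x)]\big).
\]

Let $\nu_1=\be_1$, $\nu_2=\be_2$ and $\nu_3=\be_1-\be_2$. The lattice lines on which $\nu_d\cdot x$ is constant are said to have direction $d$; those of direction $1$ are the \emph{columns}. Given $V\subset V_N$, define
\[
\cL^{(d)}F(h)=N^2\sum_{S,\pm}\frac{F(h\pm\one_S)-F(h)}{|S|},
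\]
where the sum runs over the segments $S\subset V$ of direction $d$ and the signs such that $h\pm\one_S\in\Omega_N$. The \emph{tower dynamics} has generator $\cL^{(1)}$, with $V=V_N$. Smaller sets $V$ will be needed in Section \ref{sec:glauber}.

Permuting the three axes of the cubes permutes the directions and changes $h$ only by a linear function. Every statement proved for $d=1$ therefore holds for each $d$. We omit the superscript when $d=1$, and we often omit the index $N$.

A \emph{move} is a pair $e=(h,h+\one_S)$ as above. We write $|e|=|S|$, and $z_e$ for the midpoint of $S$. A move with $S=\{x\}$ is a \emph{flip}, denoted by $(h,x)$. On the segment of a move of direction $1$ the height is constant. Such a move displaces one vertical particle by $|e|$ steps, and it is a succession of $|e|$ flips, which it is said to \emph{contain}.

For $F:\Omega_N\to\R$, and for a function $g$ on flips, set
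\[
G_F(e)=N^2\,\frac{F(h+\one_S)-F(h)}{|S|},\qquad J_F(h,x)=\sum_{e\ni(h,x)}G_F(e),\qquad
[g]=\frac1{N^2Z}\sum_{(h,x)}g(h,x).
\]
Note that $G_F(e)$ is the average of $G_F$ over the flips contained in $e$. The Dirichlet form of $\cL$ is
\begin{equation}\label{eq:dir}
\cE(F,H)=\frac1{N^2Z}\sum_e|e|\,G_F(e)G_H(e)=[J_FG_H].
\end{equation}
Let $\Pi$ be the conditional expectation given the heights outside $V$. Two height functions that agree outside $V$ are connected by flips in $V$, through their maximum. Hence $\Pi$ is the projection onto the kernel of $\cL$.

Finally, two flips are called \emph{neighbours} in two cases. They are \emph{parallel} if they have the form $(h,x)$ and $(h+\one_y,x)$, with $y\ne x$ not adjacent to $x$. They are \emph{consecutive} if they have the form $(h,x)$ and $(h+\one_x,y)$, with $y$ adjacent to $x$.

\subsection{The SPDE}

Let $\cT$ be the open triangle of slopes $\rho=(\rho_1,\rho_2)$ such that $\rho_1$, $\rho_2$ and $\rho_3=1-\rho_1-\rho_2$ are positive. The Hessian of the surface tension is
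\[
\Sigma=\pi\begin{pmatrix}\cot\pi\rho_1+\cot\pi\rho_3&\cot\pi\rho_3\\ \cot\pi\rho_3&\cot\pi\rho_2+\cot\pi\rho_3\end{pmatrix},\qquad\det\Sigma=\pi^2 .
\]
We set
\[
\mu_d=\frac1{\nu_d\cdot\Sigma\nu_d},\qquad c=\frac{\Sigma_{12}}{\Sigma_{11}},\qquad r=\frac{\mu_2}{\mu_1},\qquad
\zeta=c+i\pi\mu_1=\frac{\sin\pi\rho_1}{\sin\pi\rho_2}\,e^{i\pi\rho_3}.
\]
The map $\rho\mapsto\zeta$ is a diffeomorphism from $\cT$ onto the upper half-plane, and $r=|\zeta|^{-2}$. In particular $\min(\mu_1,\mu_2)\to0$ as $\rho\to\partial\cT$.

Let $\pi_\rho$ be the translation invariant ergodic Gibbs measure of slope $\rho$. We use the following four known results.
\begin{enumerate}
\item[(K1)] \cite{CKP,DS} Let $\bar h$ be the limit shape. The liquid region $U=\{x\in\fR:\nabla\bar h(x)\in\cT\}$ is open. On $U$, the slope $\rho=\nabla\bar h$ is smooth and $\sum_{i,j}\Sigma_{ij}(\rho)\partial_i\partial_j\bar h=0$. Moreover $\rho(x)$ approaches $\partial\cT$ as $x\in U$ tends to a point of $\partial U\cap\fR$.
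\item[(K2)] \cite[Thm.~1.5]{Ag} If $x_N/N\to x\in U$, then under $m_N$ the tiling seen from $x_N$ converges locally to $\pi_{\rho(x)}$.
\item[(K3)] \cite{CF}, see also \cite{LT1}. Under $\pi_\rho$, the mean number of vertical segments $S\ni0$ such that $h+\one_S$ is a height function equals $\mu_1$.
\item[(K4)] \cite{Ke,dT} Under $\pi_\rho$, the moments of the height converge to those of the free field. We only need the following case: for $\varphi\in C_c^\infty(\R^2)$ and the constant matrix $\Sigma=\Sigma(\rho)$, the variance of $N^{-2}\sum_x\DS\varphi(x/N)h(x)$ tends to $\cD(\varphi)$.
\end{enumerate}
In (K4) the additive constant in $h$ is immaterial, since the Riemann sums of $\DS\varphi$ decay faster than any power of $N$.

From now on the coefficients are evaluated at $\rho(x)$, which defines \eqref{eq:she}. The equation in (K1) is the complex Burgers equation $\partial_1\zeta+\zeta\partial_2\zeta=0$ of \cite{KO}. Its real and imaginary parts give $\partial_1\mu_1+\partial_2(c\mu_1)=0$ and $\Sigma\nabla\mu_1=(-\partial_2c,\partial_1c)$. Hence, for $d=1$ and so for every $d$,
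\begin{equation}\label{eq:divfree}
\dv(\mu_d^2\,\Sigma\nu_d)=0,\qquad\DS\mu_d=0 .
\end{equation}
It follows that $\DS(\mu_2\varphi)=\mu_2^{-1}\dv\big(r^2\partial_1\varphi\;\mu_1^2\Sigma\nu_1+\partial_2\varphi\;\mu_2^2\Sigma\nu_2\big)$, which expands to
\begin{equation}\label{eq:operator}
\DS(\mu_2\varphi)=2(\partial_1+c\partial_2)(r\partial_1\varphi)-r\partial_1^2\varphi+\partial_2^2\varphi .
\end{equation}

\subsection{A Bochner identity}

In this subsection $V\subset V_N$ is arbitrary. Vertical particles keep their order within a column, so we may label them. We write $\cL=\sum_iL_i$, where $L_i$ moves particle $i$.

Consider two moves of different particles that have a configuration in common. Either they commute, and they span a \emph{square} of four configurations, or one of them adds a cube that rests on a cube removed by the other. In the second case we say that they are in \emph{conflict}; they then lie in adjacent columns.

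\begin{lemma}\label{le:conflict}
A move $e$ is in conflict with at most $|e|$ moves of each adjacent column. Equality holds if $V$ contains the maximal segment of that column that borders the segment of $e$ and on which $h$ is constant.
\end{lemma}

\begin{proof}
By the symmetry $h(x)\mapsto-h(-x)$ it is enough to consider the column on the right. Suppose that $e=(h,h')$ adds the cubes $((t,y),s)$ for $a\le y\le b$. Then $h(t+1,\cdot)=s$ on a maximal interval $[a',b']\supset[a,b+1]$. A conflicting move in column $t+1$ is of one of two types, for some $y\in[a,b]$: it lowers $h$ on $[a',y]$, or it raises $h'$ on $[y+1,b']$. Provided that its segment lies in $V$, the first is allowed if and only if $h(t+2,y+1)\le s$, and the second if and only if $h(t+2,y+1)\ge s+1$.
\end{proof}

We replace each missing conflict by a conflict with a \emph{fictitious move}, placed at $z_e\pm\be_1$, on which every $G_F$ vanishes. Let $\cK$ be the set of conflicts $(e,e')$, written with $e$ on the left. Every true move $e$ now appears exactly $|e|$ times as first entry and $|e|$ times as second entry.

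\begin{proposition}[Bochner identity]\label{pr:bochner}
Let $\square F$ denote $N^2$ times the mixed second difference of $F$ on a square with sides $e,e'$. Then
\begin{equation}\label{eq:bochner}
\|\cL F\|^2=\sum_i\langle F,L_i(L_i+2N^2)F\rangle+\frac2Z\sum_{\rm squares}\frac{(\square F)^2}{|e||e'|}
+\frac1Z\sum_{(e,e')\in\cK}\big(G_F(e')-G_F(e)\big)^2 .
\end{equation}
All three terms are non-negative, and
\begin{equation}\label{eq:neigh}
\frac1Z\sum_{\text{neighbouring flips }e,e'}\big(G_F(e')-G_F(e)\big)^2\le C\|\cL F\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We have $L_iF(h)=\sum\pm G_F(e)$, summed over the moves of $i$ with endpoint $h$. The sign is $+$ when $h$ is the lower endpoint. For $i\ne j$, we expand the product and group the four corners of each square:
\begin{equation}\label{eq:LiLj}
Z\langle L_iF,L_jH\rangle=\sum_{\rm squares}\frac{\square F\,\square H}{|e||e'|}-\sum_{\rm conflicts}G_F(e)G_H(e'),
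\end{equation}
where $e$ moves $i$ and $e'$ moves $j$. On the other hand, $\sum_\cK(G_F(e)^2+G_F(e')^2)=2N^2Z\,\cE(F)$. Summing \eqref{eq:LiLj} with $H=F$ gives \eqref{eq:bochner}.

When the other particles are fixed, $N^{-2}L_i$ is the generator of the chain on an interval that jumps from $y$ to $y'$ at rate $1/|y-y'|$. Expanding $(y'^k-y^k)/(y'-y)$ and summing over $y'$ shows that it maps $y^k$ to a polynomial with leading term $-2(1+\frac12+\dots+\frac1k)y^k$. So $-N^{-2}L_i$ has eigenvalues $0$ and $2$ on affine functions, and its other eigenvalues $\lambda$ are at least $3$. For these, $\lambda(\lambda-2)\ge\lambda$. The first term of \eqref{eq:bochner} is thus at least $Z^{-1}\sum_e|e|(G_F(e)-\gamma(e))^2$, where $\gamma$ is constant on each such interval.

Parallel flips are controlled by the second term of \eqref{eq:bochner}. Consecutive flips are controlled by the first term if they lie in the same column, and by the third otherwise. This proves \eqref{eq:neigh}.
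\end{proof}

For a smooth function $\chi$ of $x_1$, let $\cL_\chi=\sum_i\chi(t_i/N)L_i$, where $t_i$ is the column of particle $i$. Parts (a) and (c) of the next lemma are forms of estimates of Wilson \cite{Wi}.

\begin{lemma}\label{le:tools}
The following hold with constants independent of $N$ and $V$.
\begin{enumerate}
\item[(a)] $\cE(F)\le C\|\cL F\|^2$ and $\|F-\Pi F\|^2\le C\cE(F)$.
\item[(b)] $|\langle\cL_\chi F,\cL H\rangle-\langle\cL F,\cL_\chi H\rangle|\le C_\chi\|\cL F\|\,\cE(H)^{1/2}$.
\item[(c)] If $-\cL F=\Phi$ and $G_\Phi\le K$ for some $K\ge0$, then $G_F\le CK$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $a_t^2=Z^{-1}\sum|e|G_F(e)^2$, summed over the moves in column $t$. By the triangle inequality, the last term of \eqref{eq:bochner} is at least $\sum_t(a_{t+1}-a_t)^2$. Since $a_t=0$ for $|t|>CN$, this dominates a multiple of $N^{-2}\sum_ta_t^2=\cE(F)$. The second bound follows by the spectral theorem.

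(b) Write $\chi_e$ for the value of $\chi$ on the column of $e$. The square terms in \eqref{eq:LiLj} are symmetric in $i,j$, so the difference equals
\[
-\frac1Z\sum_\cK(\chi_e-\chi_{e'})\big(G_F(e)G_H(e')-G_F(e')G_H(e)\big).
\]
With $p=G_FG_H$, the last factor is $(G_F(e)-G_F(e'))(G_H(e)+G_H(e'))-(p(e)-p(e'))$. By Cauchy--Schwarz and \eqref{eq:bochner}, the first part contributes at most $C_\chi\|\cL F\|\cE(H)^{1/2}$. In the second part, the coefficient of $p(e)$ is $|e|/Z$ times a second difference of $\chi$, which is $O(N^{-2})$. It contributes at most $C_\chi\cE(F)^{1/2}\cE(H)^{1/2}$, and we conclude with (a).

(c) Let $\phi(e)=(R^2-(t/N)^2)/2$ for $e$ in column $t$, with $R$ so large that $\phi>0$. Let $K'>K$ and suppose that $G_F-K'\phi$ has a positive maximum. It is attained at a flip $e$. Let $e^-,e^+$ be its two conflicts. We claim that
\begin{equation}\label{eq:maxp}
N^{-2}G_{\cL F}(e)\le G_F(e^+)+G_F(e^-)-2G_F(e).
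\end{equation}
Indeed, $e^\pm$ contributes $G_F(e^\pm)$ to the left-hand side. A move $e'$ that commutes with $e$ contributes $(G_F(\tilde e)-G_F(e))/|e'|\le0$, where $\tilde e$ is the side of the square opposite to $e$. Finally, number the positions of the particle of $e$ by increasing volume, so that $e=(k,k+1)$. This particle contributes
\[
-2G_F(e)+\sum_{j>k+1}\big(G_F(k+1,j)-G_F(k,j)\big)+\sum_{j<k}\big(G_F(j,k)-G_F(j,k+1)\big).
\]
Both sums are non-positive, since including a maximal term cannot decrease an average. This proves \eqref{eq:maxp}. By maximality its right-hand side is at most $-K'N^{-2}$, so $G_\Phi(e)\ge K'$, a contradiction.
\end{proof}

\subsection{Local averages}

From now on $U'\subset U$ is open and $V$ contains $V_N\cap NU'$. For $V=V_N$ we take $U'=U$. A lattice segment is \emph{empty} if none of its edges is a particle. Let $\ell=\ell_x(h)$ be $3$ plus the length of the longest empty segment, in any direction, that comes within distance $2$ of $x$.

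\begin{lemma}\label{le:tail}
The variable $\ell_x$ has an exponential tail under $m_N$, uniformly in large $N$ and in $x/N$ in a compact subset of $U$. The same holds under $\pi_{\rho(x)}$, uniformly for $\rho(x)$ in a compact subset of $\cT$.
\end{lemma}

\begin{proof}
We use a switching argument of the type in \cite{Kuo}. Consider two edges $b,b'$ of a segment, and condition on the absence of particles between them. Superpose a matching in which both are particles and a matching in which neither is. Colour the triangles black and white according to their orientation. Orient the resulting cycles so that the first matching goes from black to white.

A cycle through both $b$ and $b'$ would cross the segment twice in a row in the same direction, which a simple closed curve cannot do. Exchanging the two matchings along the cycle through $b'$ therefore gives a pair with a particle only at $b$ in the first matching and only at $b'$ in the second. This map is injective, so $b$ and $b'$ are negatively correlated under the conditioning.

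By induction, the probability that a segment is empty is at most the product of the corresponding probabilities for its edges. By (K2) these are bounded away from $1$ within distance $\delta N$ of $x$. Since $\ell_x\le CN$, the first claim follows. The product bound passes to the local limit, which gives the second.
\end{proof}

A function $f$ of a tiling of the plane is \emph{tempered} if $|f|\le C\ell_0^C$ and $f\one_{\ell_0\le n}$ depends only on the tiling within distance $Cn$ of the origin. Let $\tau_xh$ be the tiling seen from $x$. Averaging over large boxes and using (K2), ergodicity and Lemma \ref{le:tail}, we get for $\theta\in C_c(U)$
\begin{equation}\label{eq:lln}
\frac1{N^2}\sum_x\theta(x/N)f(\tau_xh)\longrightarrow\int\theta(x)\,\pi_{\rho(x)}[f]\,dx\qquad\text{in }L^2(m_N).
\end{equation}
Here and below we discard the event that an empty segment of length of order $N$ meets a given compact subset of $U$. It has exponentially small probability, and all our quantities are polynomially bounded in $L^2$. Outside this event, the boundary of $V$ plays no role near the support of a test function in $U'$.

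Let $\cX$ be the set of tilings of the plane in which a cube can be added at the origin. A \emph{form} is a function $\xi$ on $\cX$. We view it as a function on flips, by $\xi(h,x)=\xi(\tau_xh)$, and we write $\langle\xi,\xi'\rangle_\rho=\int_\cX\xi\xi'\,d\pi_\rho$. A form is \emph{closed} if its circulation around every square of four flips vanishes almost surely. Inside a bracket $[\,\cdot\,]$, forms are evaluated at $\tau_xh$ and functions on $U$ at $x/N$.

\begin{lemma}\label{le:erg}
\begin{enumerate}
\item[(a)] Let $h\le h'$ differ by a finite set of cubes that is connected for the relation ``rests on''. Then any two flips between $h$ and $h'$ are joined by a chain of neighbouring flips between $h$ and $h'$.
\item[(b)] A form that takes equal values on neighbouring flips, $\pi_{\rho(x)}$-almost surely, is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Two flips that add the same cube to $h_1$ and to $h_2$ are joined by parallel flips, through $h_1\vee h_2$. If $q'$ rests on $q$, add to $h$ all the missing cubes strictly below $q'$ other than $q$. Then $q$ and $q'$ can be added by consecutive flips.

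(b) By the Gibbs property, the hypothesis holds almost surely for all finite modifications of $h$. By Lemma \ref{le:tail}, no half-line is empty. Hence every cube has finitely many absent cubes below it and finitely many present cubes above it.

Given two flips of $h$, take a finite connected set of cubes that contains both. Remove from $h$ everything in or above this set, or add everything in or below it. Part (a) applies to the two resulting height functions. So the form takes a single value on the flips of $h$. This value is translation invariant, hence constant.
\end{proof}

Suppose that $g_N$ are functions on flips with $[g_N^2]\le C$. By \eqref{eq:lln} and the Riesz theorem, along a subsequence there are forms $\xi_x$, with $\int_{U'}\|\xi_x\|^2_{\rho(x)}dx\le C$, such that
\begin{equation}\label{eq:weak}
[\theta fg_N]\longrightarrow\int\theta(x)\langle f,\xi_x\rangle_{\rho(x)}\,dx
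\end{equation}
for all $\theta\in C_c(U')$ and all tempered forms $f$. We call $\xi$ a \emph{local limit} of $g_N$; this is the two-scale limit of homogenization theory.

\begin{lemma}\label{le:local}
\begin{enumerate}
\item[(a)] If $[G_F^2]\le C$, the local limits of $G_F$ are closed for almost every $x$.
\item[(b)] If $\|\cL F\|\le C$, every local limit of $G_F$ is a constant form $\xi_x=\bar G(x)$. If $G_F$ is also uniformly bounded, the same holds for $G_F^2$.
\item[(c)] Let $\osc(h,x)$ be the maximum of $|G_F(e)-G_F(h,x)|$ over the moves $e$, in any direction, that contain $(h,x)$ or are in conflict with a move containing it. Fictitious moves are excluded. If $\|\cL F\|\le C$, then $[\ell^{-C'}\osc^2]\le C'N^{-2}$ for some $C'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Flips preserve $m_N$ and $\pi_\rho$, and a bounded translation changes $\theta(x/N)$ by $o(1)$. Thus, if $g_N$ is evaluated at a flip obtained from $(h,x)$ by a fixed local modification and translation, its local limit is transformed in the same way. This gives (a). In (b), $[G_F^2]\le\cE(F)\le C$, and by \eqref{eq:neigh} the local limit takes equal values on neighbouring flips. We conclude with Lemma \ref{le:erg}(b).

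For (c), apply Lemma \ref{le:erg}(a) to the cubes of one move, or of two moves in conflict. This joins $(h,x)$ to each flip of $e$ by a chain of $O(\ell^2)$ neighbouring flips. Along it, at most two particles move, by $O(\ell)$ steps. A given link is therefore used by at most $Cn^C$ flips $(h,x)$ with $\ell=n$. The claim follows from Cauchy--Schwarz and \eqref{eq:neigh}.
\end{proof}

Set $w^{(d)}(\varphi)=\cL^{(d)}u_N(\varphi)$. We attach to a flip $(h,x)$ the following tempered quantities. First, $\sn^{(d)}$ is the number of moves of direction $d$ that contain it. By (K3) and the Gibbs property, $\langle\sn^{(d)},1\rangle_\rho=\mu_d$. Next, $k^{(d)}_z$ and the matrix $q^{(d)}$ are defined by
\[
w^{(d)}(\varphi)(h+\one_x)-w^{(d)}(\varphi)(h)=\sum_zk^{(d)}_z\,\varphi\Big(\frac{x+z}N\Big),\qquad
q^{(d)}=\frac12\sum_zk_z^{(d)}\,z\otimes z .
\]
When $G_F(e)$ depends only on the column of $e$, the computation leading to \eqref{eq:maxp} gives an equality. This is the gradient condition:
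\begin{equation}\label{eq:sumrule}
\sum_{z:\ \nu_d\cdot z=t}k^{(d)}_z=\one_{t=1}+\one_{t=-1}-2\cdot\one_{t=0}.
\end{equation}
Finally, with moves and conflicts of direction $d$, we set
\[
\mathbf j^{(d)}=\sum_{e\ni(h,x)}\frac1{|e|}\sum_{e':\,(e,e')\in\cK}(z_{e'}-z_e).
\]

For $F=u_N(\varphi)$, the quantity $G_F(e)$ is the average of $\varphi(\cdot/N)$ over the segment of $e$. If $\varphi$ is smooth, this gives $J_F=\varphi\sn+O(\ell^C/N)$. By \eqref{eq:lln}, and by Lemma \ref{le:tools}(a) with $V=V_N$,
\begin{equation}\label{eq:apriori}
\cE(u_N(\varphi),u_N(\theta))\to\int\mu_1\varphi\theta,\qquad\|u_N(\theta)\|\le C\|\theta\|_\infty,
\end{equation}
for test functions supported in a fixed compact subset of $U'$.

We also have
\begin{equation}\label{eq:wbound}
\|w^{(d)}(\varphi)\|\le C_\varphi,\qquad\varphi\in C_c^\infty(U').
\end{equation}
Indeed, for $F=u_N(\varphi)$ the squares in \eqref{eq:bochner} vanish. The first term does not see affine functions of the particle, so it involves only differences of $G_F$ between nearby moves, as does the third. These differences are $O(\ell/N)$, and Lemma \ref{le:tail} applies.

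\begin{lemma}\label{le:coef}
For $\rho=\rho(x)$ we have $\langle\sn,q_{12}\rangle_\rho=c\mu_1$ and $\langle\mathbf j^{(d)},1\rangle_\rho=\mu_d^2\,\Sigma\nu_d$.
\end{lemma}

\begin{proof}
We work under $\pi_\rho$ with $d=1$. By the Gibbs property and Lemma \ref{le:tail}, formulas \eqref{eq:dir} and \eqref{eq:bochner} remain valid for $F=u_N(\varphi)$, $\varphi\in C_c^\infty(\R^2)$. Write $J_F=\sum_yn_y\,\varphi((x+y)/N)$, where $y$ runs over vertical vectors and $\sum_yn_y=\sn$. Then
\[
\|w(\varphi)\|^2=-\sum_{y,z}\langle n_y,k_z\rangle_\rho\sum_x\varphi\Big(\frac{x+y}N\Big)\varphi\Big(\frac{x+z}N\Big).
\]
Since $\sum_zk_z=0$, this tends to $\int\nabla\varphi\cdot a\nabla\varphi$, with $a=\frac12\sum_{y,z}\langle n_y,k_z\rangle_\rho\,(z-y)\otimes(z-y)$. By \eqref{eq:sumrule}, $a_{11}=\mu_1$ and $a_{12}=\langle\sn,q_{12}\rangle_\rho$.

We can compute the same limit from \eqref{eq:bochner}. The first term contributes only to $a_{22}$. In the third, $z_{e'}-z_e$ has first coordinate $1$. Hence $a\be_1=\langle\mathbf j,1\rangle_\rho$.

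Now $\langle w(\varphi),u_N(\DS\varphi)\rangle\to\mu_1\cD(\varphi)$. By Cauchy--Schwarz and (K4), $\int\nabla\varphi\cdot a\nabla\varphi\ge\mu_1^2\cD(\varphi)$ for all $\varphi$. So the matrix $a-\mu_1^2\Sigma$ is non-negative. Its first diagonal entry vanishes, and therefore so does its first column.
\end{proof}

\subsection{Discrete integration by parts}

The next result is our form of the Boltzmann--Gibbs principle.

\begin{proposition}\label{pr:bg}
Let $\psi\in C_c^\infty(U')$. If $\Phi=\Phi_N$ satisfies $\Pi\Phi=0$ and $\cE(\Phi)\le C$, then
\[
\big\langle\Phi,\ w(\psi/\mu_1)-u_N(\DS\psi)\big\rangle\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Let $F$ solve $\cL F=\Phi$. By Lemma \ref{le:tools}(a), $\|\cL F\|\le C$. It suffices to argue along a subsequence on which $G_F$ has a local limit $\bar G$. Put $g=-\mu_1\bar G$. For $\theta\in C_c^\infty(U')$,
\begin{equation}\label{eq:g}
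\langle\Phi,u_N(\theta)\rangle=-[\theta\,\sn\,G_F]+o(1)\longrightarrow\int g\theta .
\end{equation}
For a smooth function $\chi$ of $x_1$ and for $\varphi\in C_c^\infty(U')$, define $\Lambda^{(d)}(\chi,\varphi)=\langle\cL_\chi F,w^{(d)}(\varphi)\rangle$.

\emph{Step 1: comparison of two directions.} We claim that
\begin{equation}\label{eq:switch}
E(\chi,\varphi):=\Lambda^{(1)}(\chi,r\varphi)-\Lambda^{(2)}(\chi,\varphi)\longrightarrow0 .
\end{equation}
The function $W=w^{(1)}(r\varphi)-w^{(2)}(\varphi)$ satisfies $\Pi W=0$, so $W=\cL H$ for some $H$. By \eqref{eq:wbound} and Lemma \ref{le:local}(b), the local limits of $G_H$ are constant forms. Since $r\mu_1=\mu_2$,
\[
\cE(H)=-\langle H,W\rangle=\big[\varphi\,(r\sn^{(1)}-\sn^{(2)})\,G_H\big]+o(1)\longrightarrow0 .
\]
By Lemma \ref{le:tools}(b), $E(\chi,\varphi)=\langle\cL_\chi F,\cL H\rangle=\langle\Phi,\cL_\chi H\rangle+o(1)$. The last scalar product is at most $C_\chi\cE(\Phi)^{1/2}\cE(H)^{1/2}$ in absolute value, which proves \eqref{eq:switch}.

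\emph{Step 2: Taylor expansion.} As in \eqref{eq:dir},
\[
\Lambda^{(d)}(\chi,\varphi)=-N^2\Big[\chi\,J_F\sum_zk_z^{(d)}\varphi\Big(\frac{x+z}N\Big)\Big].
\]
Expand $\varphi$ at $x/N$. By \eqref{eq:sumrule} the term of order zero vanishes, and the term of order one involves only the derivative along the lines of direction $d$. In the term of order two, Lemma \ref{le:local}(c) allows us to replace $J_F$ by $\sn^{(1)}G_F$. The remainder is $O(1/N)$. With $Q^{(d)}=\langle\sn^{(1)},q^{(d)}\rangle_\rho/\mu_1$, we obtain
\begin{align*}
\Lambda^{(1)}(\chi,\varphi)&=K^{(1)}_N(\chi\,\partial_2\varphi)+\int g\chi\sum_{i,j}Q^{(1)}_{ij}\partial_i\partial_j\varphi+o(1),\\
\Lambda^{(2)}(\chi,\varphi)&=K^{(2)}_N(\chi\,\partial_1\varphi)+\int g\chi\sum_{i,j}Q^{(2)}_{ij}\partial_i\partial_j\varphi+o(1).
\end{align*}
Here $K^{(1)}_N(\theta)=-N[\theta J_F\sum_zz_2k^{(1)}_z]$ and $K^{(2)}_N(\theta)=-N[\theta J_F\sum_zz_1k^{(2)}_z]$. We use only that these functionals are linear in $\theta$. By \eqref{eq:sumrule} and Lemma \ref{le:coef}, $Q^{(1)}_{11}=Q^{(2)}_{22}=1$ and $Q^{(1)}_{12}=c$.

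\emph{Step 3: elimination.} Let $\theta\in C_c^\infty(U')$. In the combination $E(1,x_1^2\theta)-2E(x_1,x_1\theta)+E(x_1^2,\theta)$ both functionals cancel, and what remains is $2\int g\theta\,(r-Q^{(2)}_{11})+o(1)$. Hence $gQ^{(2)}_{11}=gr$. In $E(1,x_1\theta)-E(x_1,\theta)$ only $K_N^{(1)}$ cancels, and \eqref{eq:switch} gives
\[
K^{(2)}_N(\theta)\longrightarrow2\int g\Big((\partial_1+c\partial_2)(r\theta)-r\partial_1\theta-Q^{(2)}_{12}\partial_2\theta\Big).
\]
Take $\varphi=\psi/\mu_2$ and $\theta=\partial_1\varphi$. The unknown coefficient $Q_{12}^{(2)}$ drops out, and by \eqref{eq:operator}
\[
\Lambda^{(2)}(1,\varphi)\longrightarrow\int g\Big(2(\partial_1+c\partial_2)(r\partial_1\varphi)-r\partial_1^2\varphi+\partial_2^2\varphi\Big)=\int g\,\DS\psi .
\]
By \eqref{eq:switch}, $\langle\Phi,w(\psi/\mu_1)\rangle=\Lambda^{(1)}(1,r\varphi)$ has the same limit. By \eqref{eq:g}, so does $\langle\Phi,u_N(\DS\psi)\rangle$.
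\end{proof}

For the rest of this section $V=V_N$. Assumption \ref{as:drift} holds with $\kappa=\mu_1$ and $f_N=u_N(\psi/\mu_1)$. Indeed, the drift is handled by Proposition \ref{pr:bg}, the jumps are $O(1/N)$, and $\Gamma_N(f_N)\to\int\psi^2/\mu_1$ by \eqref{eq:lln}.

Taking $\Phi=u_N(\theta)$ and using \eqref{eq:apriori}, we also obtain
\begin{equation}\label{eq:cov}
\langle u_N(\theta),u_N(\DS\psi)\rangle\longrightarrow-\int\theta\psi,\qquad\theta\in C_c(U),\ \psi\in C_c^\infty(U).
\end{equation}
In particular $\|u_N(\DS\psi)\|^2\to\cD(\psi)$, and by Cauchy--Schwarz
\begin{equation}\label{eq:lower}
\|\theta\|_*\le\liminf_N\|u_N(\theta)\|<\infty .
\end{equation}
This proves Assumption \ref{as:trans}.

\subsection{The boundary condition}

Formula \eqref{eq:cov} determines the limiting covariance up to a harmonic function, which we must show to be zero. We have no information on the local statistics near $\partial\fR$, so we need a bound that holds everywhere. Let $\mu_{d,N}(x)$ be $Z^{-1}$ times the number of moves of direction $d$ whose segment contains $x$.

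\begin{lemma}\label{le:product}
For every $x\in V_N$ we have $\mu_{1,N}(x)\,\mu_{2,N}(x)\le1$.
\end{lemma}

\begin{proof}
Number the triangles around $x$ counterclockwise as $T_1,\dots,T_6$, where $T_1$ has vertices $x$, $x+\be_1$ and $x+\be_1+\be_2$. The two matchings of a move of direction $1$ through $x$ differ along the cycle of triangles that surrounds its segment $S$. Removing $T_1$ and $T_4$ cuts this cycle into two paths, each of which has a unique perfect matching. We get a matching of all the triangles except $T_1,T_4$ (compare \cite{CF}). It determines the move, because $S$ is the gap between the nearest particles above and below $x$. Likewise, moves of direction $2$ inject into matchings of all the triangles except $T_2,T_5$.

Superpose one matching of each kind. Besides cycles, we get two disjoint paths with endpoints $T_1,T_2,T_4,T_5$. Planarity forbids a path from $T_1$ to $T_4$. A path from $T_1$ to $T_2$ would have an even number of edges, which is impossible since these triangles have different colours. So $T_1$ is joined to $T_5$. Exchange the matchings along this path, and add the pairs $T_4T_5$ to the first and $T_1T_2$ to the second. This gives an injection into $\Omega_N\times\Omega_N$.
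\end{proof}

\begin{proposition}\label{pr:var}
For every $\theta\in C_c(U)$ we have $\|u_N(\theta)\|\to\|\theta\|_*$. In particular Assumption \ref{as:var} holds.
\end{proposition}

\begin{proof}
By \eqref{eq:apriori} and \eqref{eq:lower}, every subsequential limit of $\|u_N(\cdot)\|^2-\|\cdot\|_*^2$ is a continuous non-negative quadratic form on $C_c(U)$. It suffices to show that it vanishes at every smooth $\theta\ge0$. We fix such a $\theta$ and pass to subsequences freely.

\emph{Step 1: the covariance function.} Let $-\cL^{(d)}F_d=u_N(\theta)$. By Lemma \ref{le:tools}(c), applied to $\pm F_d$, we have $0\le G_{F_d}\le C$. By \eqref{eq:dir}, for each $d$,
\[
g_N(x):=\langle h(x),u_N(\theta)\rangle=\frac1Z\sum_eG_{F_d}(e),
\]
where the sum runs over the moves of direction $d$ whose segment contains $x$. Hence $0\le g_N\le C\min_d\mu_{d,N}$, and $g_N$ is uniformly bounded by Lemma \ref{le:product}.

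Let $g$ be a weak-$*$ limit of the rescaled functions $g_N$. Then $\|u_N(\theta)\|^2\to\int g\theta$. By \eqref{eq:cov}, $-\DS g=\theta$ in $U$, so $g$ is smooth there. The local limit of $G_{F_d}$ is $g/\mu_d$, and so $g\le C\min_d\mu_d$ on $U$.

Fix $\varepsilon>0$ and let $U_\varepsilon=\{x\in U:g>\varepsilon\}$. On this set $\rho$ stays in a compact subset of $\cT$. By (K1), the closure of $U_\varepsilon$ in $\fR$ is contained in $U$.

\emph{Step 2: a conservation law.} Each move appears equally often in the two entries of $\cK$. So $\sum_\cK(p(e')-p(e))=0$ for any function $p$ that vanishes on fictitious moves. Let $\eta$ be a smooth function and write $\eta_e=\eta(z_e/N)$. For $k\in\{1,2\}$ and any $F$, we get
\begin{equation}\label{eq:flux}
\frac1{NZ}\sum_\cK(\eta_{e'}-\eta_e)\,G_F(e)^k=-\frac1{NZ}\sum_\cK\eta_{e'}\big(G_F(e')^k-G_F(e)^k\big).
\end{equation}

\emph{Step 3: finite energy.} Apply \eqref{eq:flux} to the conflicts of direction $d'$, with $F=F_d$, $k=1$ and $\eta\in C_c^\infty(U_\varepsilon)$. By Lemma \ref{le:local}(c), the left-hand side is $[\nabla\eta\cdot\mathbf j^{(d')}\,G_F]+o(1)$. The right-hand side is bounded by
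\[
CN\big[|\eta|\,\ell^C\osc\big]+o(1)\le C\big[\eta^2\ell^{C''}\big]^{1/2}+o(1).
\]
Lemmas \ref{le:tail} and \ref{le:coef} then give
\[
\Big|\int\frac g{\mu_d}\ \mu_{d'}^2\,\Sigma\nu_{d'}\cdot\nabla\eta\,\Big|\le C_\varepsilon\|\eta\|_{L^2}.
\]
By \eqref{eq:divfree}, and since $d'$ is arbitrary, $\nabla(g/\mu_d)\in L^2(U_\varepsilon)$.

Comparing $d=1$ and $d=2$ shows that $\nabla\log|\zeta|\in L^2(U_\varepsilon)$. By the Burgers equation, this means that $\partial_2\log\zeta$ and $\zeta\,\partial_2\log\zeta$ have square integrable real parts. Since $\operatorname{Im}\zeta$ is bounded below, $\nabla\rho$ and $\nabla g$ belong to $L^2(U_\varepsilon)$. Thus $v=(g-\varepsilon)^+\one_U$ and $v\rho$ are bounded and locally Lipschitz in $\fR$, and they belong to $H^1(\fR)$.

\emph{Step 4: the trace of $v$ vanishes.} Let $p$ be a smooth point of $\partial\fR$, with tangent vector $\tau$. We show that the average of $v$ over $\fR\cap B(p,s)$ tends to $0$ with $s$. Suppose not. The Dirichlet energies of $v(p+s\,\cdot)$ and $(v\rho)(p+s\,\cdot)$ tend to $0$ on bounded sets. So along some sequence $s\to0$ these functions converge to constants $v_0>0$ and $v_0\rho_0$, with $\rho_0\in\cT$. The convergence holds in $H^1_{\rm loc}$ of a half-plane. After a further extraction, it is locally uniform on almost every line parallel to $\tau$.

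At most one direction $d$ has $\nu_d\cdot\tau=0$, and at most one has $\Sigma(\rho_0)\nu_d$ parallel to $\tau$. Choose a direction with neither property; by symmetry we take it to be $d=1$. Then $\tau=(1,\alpha)$ with $\alpha\ne c(\rho_0)$, and we may suppose that $\fR$ lies below its boundary near $p$. Use the coordinates
\[
y_1=\frac{x_1-p_1}s,\qquad y_2=\frac{x_2-p_2-\alpha(x_1-p_1)}s .
\]
Choose a line $y_2=-b$ of uniform convergence, with $1<b<2$, and fix a large $M$. For small $s$ in our sequence, there is a thin closed strip $B=\{|y_1|\le M,\ |y_2+b|\le\delta\}$ contained in $U_\varepsilon$ on which $|c-c(\rho_0)|<|c(\rho_0)-\alpha|/2$. Moreover $\{|y_1|\le M,\ 1\le y_2\le2\}$ does not meet $\overline\fR$.

Fix such an $s$ and let $\eta=\eta_1(y_1/M)\eta_2(y_2)$. Here $\eta_1\ge0$ is a fixed bump function on $(-1,1)$. The function $\eta_2$ increases from $0$ to $1$ across $B$, stays equal to $1$ up to $y_2=1$, and decreases to $0$ on $[1,2]$. Inside $\overline\fR$, the derivative $\partial_2\eta$ is supported in $B$.

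Apply \eqref{eq:flux} in direction $1$, with $F=F_1$ and $k=2$. Let $\tilde g$ be defined like $g$, with $G_F^2$ in place of $G_F$. Then $0\le\tilde g\le C$ everywhere, and $\tilde g\ge g^2/\mu_1$ on $U$ by Cauchy--Schwarz.

If the segments of $e$ and $e'$ do not come within distance $2$ of $NB$, then $\eta$ is constant along each of them. In that case, however long they are,
\[
\eta_{e'}-\eta_e=N^{-1}\partial_1\eta(x/N)+O(N^{-2})\quad\text{for every $x$ in the segment of $e$.}
\]
For the other conflicts there is an additional term $N^{-1}\partial_2\eta\,(z_{e'}-z_e)_2+O(\ell^2N^{-2})$. Since $B$ is a compact subset of $U$, Lemmas \ref{le:tail}, \ref{le:local} and \ref{le:coef} apply to this term. So the left-hand side of \eqref{eq:flux} tends to
\[
\int\tilde g\,\partial_1\eta+\int_B\tilde g\,c\,\partial_2\eta=\frac1{Ms}\int\tilde g\,\eta_1'\eta_2+\frac1s\int_B\tilde g\,(c-\alpha)\,\eta_1\eta_2' .
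\]
The absolute value of this limit is at least $C^{-1}Ms-Cs$, with $C$ independent of $M$ and $s$.

By Cauchy--Schwarz and \eqref{eq:bochner}, the right-hand side of \eqref{eq:flux} is bounded by
\[
\|u_N(\theta)\|\Big(\frac1{N^2Z}\sum_\cK\eta_{e'}^2\big(G_F(e)+G_F(e')\big)^2\Big)^{1/2}\le C\Big(\int\tilde g\,\eta^2\Big)^{1/2}+o(1)\le Cs\sqrt M+o(1).
\]
For large $M$ this is a contradiction. Hence $v$ has zero trace on the smooth arcs of $\partial\fR$. Since $v$ is bounded and the finitely many corners have zero capacity, $v\in H^1_0(\fR)$.

\emph{Step 5: conclusion.} Let $\phi_n\in C_c^\infty(\fR)$ tend to $v$ in $H^1$, and set $v_n=v\wedge\phi_n^+$. These functions are Lipschitz, have compact support in $U$, and tend to $v$ in $H^1$. They vanish outside $U_\varepsilon$, and $\Sigma$ is bounded on $U_\varepsilon$. Testing $-\DS g=\theta$ against $v_n$ gives $\int\theta v=\cD(v)$. The definition of $\|\cdot\|_*$ gives $\int\theta v\le\|\theta\|_*\cD(v)^{1/2}$. Hence $\int\theta v\le\|\theta\|_*^2$. Letting $\varepsilon\to0$, we obtain $\int\theta g\le\|\theta\|_*^2$.
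\end{proof}

\subsection{Tightness}\label{ss:tight}

As in \cite{LLTZ}, we use the Lyons--Zheng decomposition \cite{LZ}. Let $\theta$ be supported in a fixed compact subset of $U$. An increment of $u_N(t,\theta)$ is half the difference of the increments of a forward and a backward martingale. Their jumps are at most $C\|\theta\|_\infty/N$. By Lemma \ref{le:tail}, $\|\Gamma_N(u_N(\theta))\|\le C\|\theta\|_\infty^2$. The Burkholder inequality gives
\[
\E\Big[\sup_{t\le\delta}|u_N(t,\theta)-u_N(0,\theta)|^4\Big]^{1/4}\le C\|\theta\|_\infty\big(\delta^{1/2}+N^{-1}\big).
\]
Apply this to the products of a smooth cutoff function with the Fourier modes of a square containing $\fR$. Since $\sum_{k\in\Z^2}(1+|k|^2)^{-\beta}<\infty$ for $\beta>1$, the same bound holds for the localized $H^{-\beta}$ norm of the increment. Likewise, \eqref{eq:apriori} bounds $u_N(0)$ in $H^{-\beta'}_{\rm loc}$ for $1<\beta'<\beta$. Together with stationarity, these bounds give Assumption \ref{as:tight}.

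All the assumptions of Theorem \ref{th:bb} have now been checked, and we obtain our first main result.

\begin{theorem}\label{th:tower}
Let $R_N$ be any sequence of domains as in Subsection \ref{ss:model}, and let the tower dynamics start from $m_N$. For every $\beta>1$, $u_N$ converges in law in $\mathbb D([0,\infty),H^{-\beta}_{\rm loc}(U))$ to the stationary solution of \eqref{eq:she} with
\[
\kappa=\mu_1=\frac{\sin(\pi\rho_1)\sin(\pi\rho_3)}{\pi\sin(\pi\rho_2)} .
\]
\end{theorem}

\begin{corollary}\label{cor:gff}
Under $m_N$, the field $u_N$ converges in law in $H^{-\beta}_{\rm loc}(U)$ to the centred Gaussian field whose covariance is the Dirichlet Green function of $-\DS$ in $U$.
\end{corollary}

Since $\det\Sigma=\pi^2$, this field is $\pi^{-1/2}$ times the Gaussian free field for the complex structure of Kenyon and Okounkov.

\begin{remark}
The system of $k$ ordered interfaces of length $2N$ in \cite[Rem.~4.8]{LLTZ} is the tower dynamics in the hexagon with sides $N,N,k$, run at twice our speed. Theorem \ref{th:tower} covers it whenever $k/N$ has a limit in $(0,\infty)$.
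\end{remark}

\section{The single-flip dynamics}\label{sec:glauber}

The single-flip dynamics performs each allowed transition $h\to h\pm\one_x$, $x\in V_N$, at rate $N^2$. We denote its generator by $\hat\cL$. Its Dirichlet form is $\hat\cE(F,H)=[G_FG_H]$. Assumptions \ref{as:trans} and \ref{as:var} do not involve the dynamics, and Subsection \ref{ss:tight} applies without change. It remains to identify the mobility and to check Assumption \ref{as:drift}.

\subsection{Closed forms and the mobility}

For a local function $f$ of the tiling, define the closed form
\[
df(h)=\sum_y\big(f(\tau_y(h+\one_0))-f(\tau_yh)\big),\qquad h\in\cX .
\]
For $\rho=\rho(x)$ with $x\in U$, let $\mathcal Y$ be the closure of these forms in $L^2(\cX,\pi_\rho)$. Let $\xi^*$ be the projection of the form $1$ onto $\mathcal Y^\perp$; it is closed. The mobility is
\begin{equation}\label{eq:muhat}
\hat\mu(\rho)=\inf_{f\ \rm local}\|1+df\|_\rho^2=\|\xi^*\|_\rho^2 .
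\end{equation}

\begin{proposition}\label{pr:hodge}
Every closed form in $L^2(\cX,\pi_\rho)$ belongs to $\mathcal Y\oplus\R\xi^*$.
\end{proposition}

\begin{proof}
Let $\xi$ be closed and orthogonal to $\mathcal Y$ and to $\xi^*$. Then $\langle\xi,1\rangle_\rho=0$, so it suffices to prove that $\xi$ has a constant sign.

For a local form $g$ and a flip $e$, define
\[
\mathcal Ag(e)=\sum_{e'\text{ parallel to }e}\big(g(e)-g(e')\big)+2g(e)-\sum_{e'\text{ consecutive to }e}g(e'),
\]
where the last sum includes the flips before and after $e$. Let $f(h)$ equal $g(h)$ if $h\in\cX$, equal $-g(h-\one_0)$ if $h-\one_0\in\cX$, and vanish otherwise. Then $\sum_yf(\tau_yh)$ is the signed sum of $g$ over the flips with endpoint $h$.

In $df(e)$, the flip $e$ contributes $-2g(e)$, and each consecutive flip $e'$ contributes $g(e')$. Each square containing $e$ contributes its two sides adjacent to $e$. Therefore $\mathcal Ag(e)+df(e)$ is the sum of the circulations of $g$ around the squares containing $e$, oriented along $e$. Since $\pi_\rho$ is invariant under flips and translations, this has two consequences:
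\[
\langle\xi,\mathcal Ag\rangle_\rho=-\langle\xi,df\rangle_\rho=0,\qquad
\langle g,\mathcal Ag\rangle_\rho\ge-\langle g,df\rangle_\rho=\sum_y\pi_\rho[f\cdot f\circ\tau_y]\ge0 .
\]
The last sum has finitely many non-zero terms, and it is non-negative because it is a limit of normalized variances.

The first sum in $\mathcal A$ is minus the generator of a reversible particle system with bounded rates of finite range. By \cite[Thm.~I.3.9]{Li} it is essentially self-adjoint on local forms. The rest of $\mathcal A$ is bounded and symmetric. So the closure of $\mathcal A$ is self-adjoint and non-negative, and $\xi$ lies in its kernel. The domain of its quadratic form is stable under composition with Lipschitz functions, and the form is
\[
\mathsf a(g,g')=\frac12\int_\cX\sum_{e'\text{ neighbour of }e}\big(g(e)-g(e')\big)\big(g'(e)-g'(e')\big)\,d\pi_\rho+\langle Pg,g'\rangle_\rho ,
\]
where $e$ is the flip at the origin and $P$ is a bounded function.

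Since $\mathsf a(\xi^+,\xi^-)\le0$ and $\mathsf a(\xi,\xi)=0$, we have $\mathsf a(\xi^+,\xi^+)=0$. So $\xi^+$ is also in the kernel. Test it against $(1-\xi^+/\delta)^+$. The term with $P$ is $O(\delta)$, and every other term is non-positive. Letting $\delta\to0$, Fatou's lemma shows that $\one_{\xi>0}$ takes equal values on neighbouring flips. By Lemma \ref{le:erg}(b), it is constant.
\end{proof}

\begin{lemma}\label{le:muhat}
The function $x\mapsto\hat\mu(\rho(x))$ is positive and continuous on $U$. For every closed form $\xi\in L^2(\cX,\pi_\rho)$,
\begin{equation}\label{eq:proj}
\langle\sn,\xi\rangle_\rho/\mu_1=\langle\xi^*,\xi\rangle_\rho/\hat\mu .
\end{equation}
\end{lemma}

\begin{proof}
For $f$ local and $\varphi\in C_c^\infty(U)$, let $\Phi=N^{-2}\sum_x\varphi(x/N)f(\tau_xh)$. Its variance tends to $0$ by \eqref{eq:lln}, so $\langle\Phi,w(\varphi)\rangle\to0$ by \eqref{eq:wbound}. By \eqref{eq:dir}, this limit is also $-\int\varphi^2\langle\sn,df\rangle_\rho$. The integrand is continuous in $x$, so $\sn$ is orthogonal to $\mathcal Y$ for every $x$. Hence $\langle\sn,\xi^*\rangle_\rho=\mu_1$, and $\hat\mu>0$. Formula \eqref{eq:proj} holds on $\mathcal Y$ and for $\xi^*$, so it holds for all closed forms by Proposition \ref{pr:hodge}.

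By \eqref{eq:muhat}, $\hat\mu$ is upper semicontinuous. Conversely, let $x_n\to x$. As in \eqref{eq:weak}, the forms $\xi^*$ at $x_n$ have a subsequential weak limit $\xi$. It is closed, it satisfies $\langle\sn,\xi\rangle_{\rho(x)}=\mu_1$, and $\|\xi\|_{\rho(x)}^2\le\liminf\hat\mu(\rho(x_n))$. By \eqref{eq:proj} and Cauchy--Schwarz, $\|\xi\|^2_{\rho(x)}\ge\hat\mu(\rho(x))$.
\end{proof}

\subsection{Discrete integration by parts and convergence}

Proposition \ref{pr:bg} requires a bound on $\cE(\Phi)$, which can be much larger than $\hat\cE(\Phi)$. We first remove this restriction.

\begin{lemma}\label{le:ibp}
Let $\psi\in C_c^\infty(U)$. If $\|\Phi\|^2+\hat\cE(\Phi)\le1$, then
\[
\langle\Phi,u_N(\DS\psi)\rangle=-\big[(\psi/\mu_1)\,\sn\,G_\Phi\big]+o(1).
\]
\end{lemma}

\begin{proof}
Let $U'$ be a neighbourhood of the support of $\psi$, with compact closure in $U$. We use the tower dynamics restricted to $V=V_N\cap NU'$. Set $\Xi=w(\psi/\mu_1)-u_N(\DS\psi)$. By \eqref{eq:dir}, it suffices to show that $\langle\Phi,\Xi\rangle\to0$.

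Proposition \ref{pr:bg}, applied to $(1-\Pi)u_N(\DS\psi)$, shows that the squared norm of this function tends to $\cD(\psi)$. By \eqref{eq:cov}, so does $\|u_N(\DS\psi)\|^2$. Hence $\|\Pi\Xi\|=\|\Pi u_N(\DS\psi)\|\to0$.

Let $H$ solve $\cL H=(1-\Pi)\Xi$, with $\Pi H=0$. Then $\cE(H)\le C$, so $\cE(H)=-\langle H,\Xi\rangle\to0$ by Proposition \ref{pr:bg}. Lemma \ref{le:tools}(c), applied to $\pm(H-u_N(\psi/\mu_1))$, gives $|G_H|\le C$. For every $K$ we therefore have
\[
[J_H^2]\le K\cE(H)+C[\sn^2\one_{\sn>K}].
\]
All the flips involved lie in a compact subset of $U$, so Lemma \ref{le:tail} gives $[J_H^2]\to0$. Thus $\langle\Phi,\cL H\rangle=-[J_HG_\Phi]\to0$.
\end{proof}

We now check Assumption \ref{as:drift} with $\kappa=\hat\mu$. Fix $\psi\in C_c^\infty(U)$ and $\varepsilon>0$, and let $\varphi=\psi/\hat\mu$. The quantity $\|1+df-\xi^*\|_\rho^2=\|1+df\|_\rho^2-\hat\mu$ is continuous in $x$. So there are a finite partition of unity $(\alpha_j)$ on the support of $\varphi$, and local functions $f^j$, such that $\|1+df^j-\xi^*\|_\rho\le\varepsilon$ on the support of $\alpha_j$. Set
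\[
f_N=u_N(\varphi)+\frac1{N^2}\sum_{j,x}(\alpha_j\varphi)(x/N)\big(f^j(\tau_xh)-m_N[f^j(\tau_xh)]\big).
\]
The jumps of $f_N$ are $O(N^{-2})$. Uniformly over flips, $G_{f_N}=\varphi\sum_j\alpha_j(1+df^j)+o(1)$. By \eqref{eq:lln}, $\|f_N-u_N(\varphi)\|\to0$, and $\Gamma_N(f_N)$ converges to a constant equal to $\int\psi^2/\hat\mu+O(\varepsilon)$.

Finally, let $\|\Phi\|^2+\hat\cE(\Phi)\le1$, and let $\xi$ be a local limit of $G_\Phi$. It is closed by Lemma \ref{le:local}(a). By Lemma \ref{le:ibp} and \eqref{eq:proj},
\[
\big\langle\Phi,\ \hat\cL f_N-u_N(\DS\psi)\big\rangle\longrightarrow\int\varphi\sum_j\alpha_j\,\big\langle\xi^*-1-df^j,\ \xi_x\big\rangle_{\rho(x)}\,dx .
\]
The right-hand side is at most $\varepsilon\|\varphi\|_{L^2}$ in absolute value. This is Assumption \ref{as:drift}, and Theorem \ref{th:bb} gives our second main result.

\begin{theorem}\label{th:glauber}
Let $R_N$ be any sequence of domains as in Subsection \ref{ss:model}, and let the single-flip dynamics start from $m_N$. For every $\beta>1$, $u_N$ converges in law in $\mathbb D([0,\infty),H^{-\beta}_{\rm loc}(U))$ to the stationary solution of \eqref{eq:she}, with the positive continuous mobility $\kappa=\hat\mu$ given by \eqref{eq:muhat}.
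\end{theorem}

\end{document}
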